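\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\N{\mathbb N}
\def\A{\mathbb A}
\def\<{\langle}
\def\>{\rangle}
\def\ssm{\smallsetminus}
\def\CK{\omega_1^{\mathrm{CK}}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}

\begin{document}

\title[Automorphism towers of finitely presented groups]{Ordinals arising from the automorphism towers of finitely presented groups}
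\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The heights of the automorphism towers of finitely presented centreless groups are precisely the computable ordinals and the Church--Kleene ordinal $\CK$. The groups that occur as outer automorphism groups of finitely presented groups are precisely the countable groups that have a recursive presentation.
\end{abstract}

\maketitle

The \emph{automorphism tower} of a centreless group $G$ is the ascending chain of groups that begins with $G_0=G$, continues with $G_{\alpha+1}=\Aut(G_\alpha)$, and takes unions at limit ordinals. Here $G_\alpha$ is identified with its group of inner automorphisms. The \emph{height} $\tau(G)$ is the least $\alpha$ with $G_{\alpha+1}=G_\alpha$. Wielandt \cite{W} proved that finite groups have finite height. Thomas \cite{T1} proved that $\tau(G)$ always exists, and that every countable ordinal is the height of a countable group. Halevi and Kaplan \cite{HK} have recently answered a question of his by constructing a countable group of height $\omega_1$.

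\smallskip

Finiteness conditions restrict the height. Hulse \cite{Hu} showed that it is countable for polycyclic groups, and Thomas \cite[Theorem 1.6]{T2} extended this to all finitely generated groups. These theorems leave open the problem of which ordinals occur. Infinite heights do: the infinite dihedral group has height $\omega+1$ (see \cite[\S1.4]{T3}), and Bartholdi and Sidki \cite{BS} showed that the Grigorchuk group has height $\omega$. But I know of no finitely presented group in the literature whose height is $\omega\cdot 2$ or more. The main result of this note solves the problem for finitely presented groups. Recall that $\CK$ is the least ordinal that is not the order type of a computable well-ordering.

\begin{thmA}\label{tA}
An ordinal $\alpha$ is the height of the automorphism tower of a finitely presented centreless group if and only if $\alpha\le\CK$.
\end{thmA}

Thus there is a greatest height among finitely presented centreless groups, and it is not a computable ordinal.

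To build tall towers we have to solve a second realisation problem. Bumagin and Wise \cite{BW} proved that every countable group is the outer automorphism group of a finitely generated group. Refinements are due to Minasyan \cite{M} and Logan \cite{Lo}, among others. None of these constructions is designed to produce finite presentations, and for finitely presented groups there is an obstruction from computability. We shall see that it is the only one. Call a group \emph{recursively presented} if it has a presentation with generators indexed by $\N$ and a recursively enumerable set of relators. Finite generation is not required.

\begin{thmA}\label{tB}
A group is isomorphic to the outer automorphism group of a finitely presented group if and only if it is recursively presented.
\end{thmA}

The method comes from Bridson's work on residual finiteness depth \cite{B}. He takes the free product of a given group with $\Z$, passes to generators of the form $b_i\zeta$, and amalgamates a copy of Deligne's central extension of $\mathrm{Sp}(2g,\Z)$ along each of them. The attached groups dictate what happens in finite quotients, and the outcome can be read from the Bass--Serre tree. He also realises countable ordinals in two steps, first in countable groups by means of wreath products, and then in finitely generated groups by an embedding that preserves the invariant. I follow both parts of this plan. The attached groups will be copies of $\SL_3(\Z)$, and their job is to dictate what happens under automorphisms. The resulting group has no outer automorphisms apart from twists, and one of the twist groups can be prescribed.

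Amalgamation with rigid groups that have property FA was used by Bridson and Short \cite{BSh} to embed groups in complete groups. Twists of graphs of groups are studied in general in \cite{BJ,Le}, and automorphisms of this kind also underlie \cite{Lo}. The reduction of automorphism towers to normaliser towers is due to Thomas \cite{T1}.

For finitely generated groups, the same arguments give a sharp bound in terms of the word problem. Given $X\subseteq\N$, let $\omega_1^X$ be the least ordinal that is not computable from $X$.

\begin{thmA}\label{tC}
Let $X\subseteq\N$. An ordinal $\alpha$ is the height of a finitely generated centreless group whose word problem is recursively enumerable in $X$ if and only if $\alpha\le\omega_1^X$. In particular, the heights of finitely generated centreless groups are the countable ordinals.
\end{thmA}

The last sentence of Theorem \ref{tC} can also be obtained by combining \cite{T2}, \cite{M} and \cite[\S2]{JST}. That route says nothing about finite presentations.

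Section \ref{s:1} recalls the connection between automorphism towers and normaliser towers. Section \ref{s:2} supplies tall normaliser towers in locally finite groups. In Section \ref{s:3} we realise an arbitrary recursively presented group as a direct factor of a centraliser in a finitely presented group. In Section \ref{s:4} we convert that centraliser into outer automorphisms and prove Theorem \ref{tB}. The existence statements in Theorems \ref{tA} and \ref{tC} follow in Section \ref{s:5}, and the upper bounds are proved in Section \ref{s:6}.

\section{Automorphism towers and normaliser towers}\label{s:1}

\begin{definition}
Let $H$ be a subgroup of a group $P$. The \emph{normaliser tower} of $H$ in $P$ is defined by $N^0(H)=H$ and $N^{\alpha+1}(H)=N_P(N^\alpha(H))$, with unions at limit ordinals. Its \emph{height} is the least $\alpha$ such that $N^{\alpha+1}(H)=N^\alpha(H)$.
\end{definition}

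The next lemma and its corollary are standard; compare \cite{T1}.

\begin{lemma}\label{l:char}
Let $S$ be a centreless group and let $S\le G\le\Aut(S)$. If $S$ is characteristic in $G$, then $G$ is centreless and conjugation defines an isomorphism $N_{\Aut(S)}(G)\to\Aut(G)$.
\end{lemma}

\begin{proof}
For $\psi\in\Aut(S)$ and $s\in S$ we have $\psi s\psi^{-1}=\psi(s)$, so the centraliser of $S$ in $\Aut(S)$ is trivial. Hence $G$ is centreless and the map is injective. Given $\phi\in\Aut(G)$, let $\psi$ be its restriction to $S$. Applying $\phi$ to the equation $gsg^{-1}=g(s)$ gives $\phi(g)(\psi(s))=\psi(g(s))$ for all $g\in G$ and $s\in S$. Thus $\phi(g)=\psi g\psi^{-1}$.
\end{proof}

\begin{corollary}\label{c:tower}
Let $S$ be a finitely generated, perfect, centreless group such that $\Out(S)$ is locally soluble. Let $G\le\Aut(S)$ be the preimage of a subgroup $\Lambda\le\Out(S)$. Then $G$ is centreless, and $G_\alpha$ is the preimage of $N^\alpha(\Lambda)$ for every ordinal $\alpha$.
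\end{corollary}

\begin{proof}
The image of a homomorphism $S\to\Out(S)$ is both perfect and soluble, so it is trivial. Therefore $S$ is characteristic in every group between $S$ and $\Aut(S)$. Now use Lemma \ref{l:char} and transfinite induction.
\end{proof}

For the upper bounds we need two facts from the work of Kaplan and Shelah \cite[\S3]{KS}.

\begin{lemma}\label{l:KS}
Let $G$ be a centreless group generated by a tuple $\underline a$, and let $\alpha$ be an ordinal.
\begin{enumerate}
\item Let $y,y'\in G_\alpha$. If $w(y,\underline a)=1\Leftrightarrow w(y',\underline a)=1$ for every word $w$, then $y=y'$.
\item If $\beta<\alpha$, then the normaliser of $G_\beta$ in $G_\alpha$ is $G_{\beta+1}$.
\end{enumerate}
\end{lemma}

\subsection{Actions on trees}\label{ss:trees}

Our reference for Bass--Serre theory is \cite{S}, and all actions on trees are without inversions. A group has \emph{property FA} if it fixes a vertex in every such action. We shall use two familiar facts.

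First, suppose that $x_0,\dots,x_n$ are automorphisms of a tree, and that each $x_i$ and each product $x_ix_j$ with $i<j$ fixes a vertex. Then $\<x_0,\dots,x_n\>$ fixes a vertex \cite[I.6.5]{S}.

Secondly, an automorphism that fixes no vertex translates along a unique axis, and its centraliser acts on that axis by translations. In particular, in a group acting with trivial edge stabilisers, such an element has infinite cyclic centraliser.

\section{Normaliser towers in countable groups}\label{s:2}

The groups in this section are Hall's wreath powers \cite{Ha} of the group of order two. For well-ordered index sets, their normaliser towers are computed in \cite[\S2]{JST}. To reach $\CK$ we need other linear orders too, so we give a proof in general.

Let $I$ be a countable linear order and let $\Omega$ be the set of finite subsets of $I$. For $i\in I$, define an involution $\sigma_i$ of $\Omega$ by
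\[
\sigma_i(\nu)=\begin{cases}\nu\,\triangle\,\{i\}&\text{if no element of $\nu$ is greater than $i$,}\\ \nu&\text{otherwise.}\end{cases}
\]
Let $P(I)$ be the group generated by the $\sigma_i$. It is transitive on $\Omega$, because we can pass from $\emptyset$ to $\nu$ by inserting the elements of $\nu$ in increasing order.

For each initial segment $J\subseteq I$, the group $P(I)$ preserves the equivalence relation $\nu\ssm J=\nu'\ssm J$. We call its classes \emph{$J$-blocks}. The stabiliser of the $J$-block containing $\emptyset$ is
\[
P_J=\{g\in P(I)\mid g(\emptyset)\subseteq J\}.
\]

\begin{lemma}\label{l:locfin}
$P(I)$ is a locally finite $2$-group. If $I$ is computable from $X$, then $P(I)$ has a presentation whose relators are recursively enumerable in $X$.
\end{lemma}

\begin{proof}
Let $F\subseteq I$ be finite. The group $\<\sigma_i\mid i\in F\>$ permutes the subsets of $F$ and preserves their nested partitions into blocks. So it acts on them as a group of automorphisms of a finite rooted binary tree.

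This action is faithful. Indeed, suppose that $\nu\in\Omega$ has elements outside $F$, and let $j$ be the largest of them. The $\sigma_i$ with $i\in F$ and $i<j$ fix every set in the orbit of $\nu$. Those with $i>j$ change only the part of $\nu$ above $j$, and they change it exactly as they change the part of $\nu\cap F$ above $j$. So a word that fixes $\nu\cap F$ also fixes $\nu$.

Hence $\<\sigma_i\mid i\in F\>$ is a finite $2$-group, and the order on $F$ determines effectively which words in its generators are trivial.
\end{proof}

\begin{proposition}\label{p:clock}
Suppose that $I$ has a least element $0$ and at least one other element. Let $\beta$ be the order type of the largest well-ordered initial segment of $I$. Then the normaliser tower of $H=\<\sigma_0\>$ in $P(I)$ has height $\beta$.
\end{proposition}

\begin{proof}
For an initial segment $J$, let $J^+=J\cup\{\min(I\ssm J)\}$ if this minimum exists, and let $J^+=J$ otherwise. We claim that the normaliser of $P_J$ is $P_{J^+}$.

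The subgroup $P_J$ has index at most two in $P_{J^+}$, so it is normal there. Suppose that $g\notin P_{J^+}$, and put $\nu=g(\emptyset)$ and $j=\max\nu$. Then $j\notin J^+$, so there is $i\in I\ssm J$ with $i<j$. Let $K=\{k\in I\mid k\le i\}$. The involution $\sigma_i$ is supported on the $K$-block of $\emptyset$ and moves every $J$-block inside it. Hence $g\sigma_ig^{-1}$ is supported on the $K$-block of $\nu$, which does not contain $\emptyset$. It follows that $g\sigma_ig^{-1}\in P_J$. But $\sigma_i\notin P_J$, so $g$ does not normalise $P_J$. This proves the claim.

Now $\sigma_0$ is the transposition of $\emptyset$ and $\{0\}$, so $N^1(H)=P_{\{0\}}$. This is larger than $H$, since it contains $\sigma_i\sigma_0\sigma_i$ for $i>0$. For $\alpha\le\beta$, let $I_\alpha$ be the initial segment of order type $\alpha$. By the claim and induction, $N^\alpha(H)=P_{I_\alpha}$ for $1\le\alpha\le\beta$. These subgroups are distinct, by transitivity. Finally $I_\beta^+=I_\beta$, so the tower stops at $\beta$.
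\end{proof}

\section{Centralisers in finitely presented groups}\label{s:3}

In this section and the next, $P$ is an arbitrary countable group. Our first step is a variation on Higman's use of benign subgroups \cite{Hi}.

\begin{proposition}\label{p:W}
There is a finitely generated group $W$, with elements $s,t\in W$, that has the following properties.
\begin{enumerate}
\item $W$ retracts onto $\<s,t\>$, which is free with basis $\{s,t\}$.
\item The centraliser of $c=st$ in $W$ is isomorphic to $\Z\times P$.
\item $W$ fixes a vertex whenever it acts on a tree with trivial edge stabilisers.
\end{enumerate}
If $P$ is recursively presented, then $W$ can be chosen to be finitely presented.
\end{proposition}

\begin{proof}
Embed $P$ in an infinite, finitely generated group $L$ by the construction of Higman, Neumann and Neumann \cite[Theorem IV.3.1]{LS}. Let $L'$ be a second copy of $L$, and form the double $D=L\ast_PL'$. Then $L\cap L'=P$ in $D$.

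The construction of $L$ expresses the $k$th generator of $P$ as an explicit word in the generators of $L$. So if $P$ is recursively presented, then so is the finitely generated group $D$. In that case Higman's theorem \cite{Hi} embeds $D$ in a finitely presented group $B_0$. In all other cases we take $B_0=D$. Put $B=B_0\times\Z$ and define
\[
W=(B,\,s,\,t\mid [s,l]=[t,l']=1\ \text{ for } l\in L,\ l'\in L').
\]
As $L$ and $L'$ are finitely generated, $W$ is finitely presented if $B_0$ is. Killing $B$ gives (1).

For (2), consider the Bass--Serre tree of this HNN extension. It has two orbits of edges, and the axis of $c$ alternates between them:
\[
\dots,\ t^{-1}B,\ B,\ sB,\ stB,\ \dots
\]
The element $c$ translates this axis by $2$. Any element that commutes with $c$ translates it by an even amount, and therefore has the form $c^kb$, where $b$ fixes the axis pointwise. The two edges of the axis at the vertex $B$ have stabilisers $L'$ and $L$, so $b\in P$. Conversely, $P$ commutes with $s$ and $t$. Thus the centraliser is $\<c\>\times P$.

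For (3), note that $B$ has non-trivial centre and is not cyclic. It is therefore neither a non-trivial free product nor infinite cyclic, so it fixes a vertex $v$. No non-trivial element of $B$ fixes any other vertex. Since $s$ and $t$ centralise non-trivial subgroups of $B$, they fix $v$ as well.
\end{proof}

\subsection{A rigid system of generators}

As in \cite{B}, we now add a free factor and multiply the generators by it. Fix a generating set $\{w_0,\dots,w_n\}$ for $W$ with
\[
w_0=1,\quad w_1=s,\quad w_2=t,\quad w_3=st.
\]
Let $V=W\ast\<z\>$, with $z$ of infinite order, and put $x_i=w_iz$. The $x_i$ generate $V$.

\begin{lemma}\label{l:rigid}
If $\phi\in\Aut(V)$ sends each $x_i$ to a conjugate of $x_i^{\pm1}$, then $\phi$ is inner.
\end{lemma}

\begin{proof}
Regard $V$ as an HNN extension of $W$ over the trivial group. Proposition \ref{p:W}(3) shows that $\phi$ and $\phi^{-1}$ map $W$ into conjugates of $W$. Since $W$ fixes only one vertex of the Bass--Serre tree, $\phi(W)$ is a conjugate of $W$. We may therefore assume that $\phi(W)=W$.

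As $x_0=z$, we have $\phi(z)=yz^\eta y^{-1}$ for some $y\in V$ and $\eta=\pm1$. Consider the free product normal form of $y$. We can delete a final syllable from $\<z\>$. After composing $\phi$ with conjugation by an element of $W$, we can also delete an initial syllable from $W$. Suppose that what remains of $y$ is non-trivial. Then each $yz^ky^{-1}$ with $k\ne0$ is in normal form, has at least five syllables, and begins and ends with a syllable from $\<z\>$. An alternating product of such elements with non-trivial elements of $W$ is again in normal form, so it cannot equal $z$. This contradicts $V=\<W,\phi(z)\>$. Thus we may assume that $\phi(z)=z^\eta$.

Comparing exponent sums in $z$, we see that $\phi(x_i)=\phi(w_i)z^\eta$ is conjugate to $(w_iz)^\eta$. Conjugate cyclically reduced words of length two in a free product are cyclic permutations of each other, so $\phi(w_i)=w_i^\eta$ for all $i$. If $\eta=-1$, then $\phi$ inverts each of $s$, $t$ and $st$, which is impossible because $s$ and $t$ do not commute. So $\eta=1$ and $\phi$ is the identity.
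\end{proof}

Let $e_0=c$, and let $e_1,\dots,e_m$ be a list of the elements $x_i$ and $x_ix_j$, where $0\le i\le n$ and $i<j\le n$. We write $C_V(e)$ for the centraliser of $e$ in $V$.

\begin{lemma}\label{l:cent}
Each $e_i$ has non-zero image under some homomorphism $V\to\Z$, and
\[
\prod_{i=0}^m C_V(e_i)\cong\Z^{m+1}\times P.
\]
\end{lemma}

\begin{proof}
For $e_0$, use the exponent sum in $s$, and note that $C_V(c)=C_W(c)\cong\Z\times P$. For $i\ge1$, use the exponent sum in $z$. This also shows that $e_i$ is not conjugate into $W$, so it fixes no vertex of the tree used in Lemma \ref{l:rigid}. Hence $C_V(e_i)\cong\Z$ by \S\ref{ss:trees}.
\end{proof}

\section{Finitely presented groups realising outer automorphism groups}\label{s:4}

\subsection{The groups to be attached}

The group $\SL_3(\Z)$ is finitely presented, perfect and centreless, and it has property FA \cite[I.6.6]{S}. Hua and Reiner \cite{HR} proved that each of its automorphisms has the form $g\mapsto hgh^{-1}$ or $g\mapsto h(g^{\mathsf T})^{-1}h^{-1}$ with $h\in\GL_3(\Z)$. Since $\GL_3(\Z)=\SL_3(\Z)\times\{\pm1\}$, those of the first kind are inner.

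\begin{lemma}\label{l:SL}
There are elements $\varepsilon_0,\varepsilon_1,\ldots\in\SL_3(\Z)$ of infinite order such that:
\begin{enumerate}
\item each $\<\varepsilon_i\>$ is malnormal;
\item if $i\neq j$, then no automorphism of $\SL_3(\Z)$ maps $\<\varepsilon_i\>$ onto $\<\varepsilon_j\>$;
\item every automorphism that fixes $\varepsilon_i$ is conjugation by a power of $\varepsilon_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $p_0,p_1,\dots$ be the primes. The cubic fields $K_i=\Q(\sqrt[3]{p_i})\subset\mathbb R$ are distinct, and each has just one real embedding. By Dirichlet's theorem, the units of norm $1$ in the ring of integers $\mathcal O_i$ of $K_i$ form an infinite cyclic group $\<u_i\>$, with $u_i>1$. Let $\varepsilon_i$ be the matrix of multiplication by $u_i$ with respect to a $\Z$-basis of $\mathcal O_i$.

For $k\ne0$, the unit $u_i^k$ is irrational, so it generates $K_i$. This has two consequences. The only real eigenvalue of $\varepsilon_i^k$ is $u_i^k$. Also, a rational matrix that commutes with $\varepsilon_i^k$ represents multiplication by an element of $K_i$, so the centraliser of $\varepsilon_i^k$ in $\SL_3(\Z)$ is $\<\varepsilon_i\>$.

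If $g\varepsilon_i^kg^{-1}=\varepsilon_i^l$ with $k\ne0$, then the eigenvalues show that $k=l$, and hence $g\in\<\varepsilon_i\>$. This proves (1). The image of $\varepsilon_i$ under an automorphism has real eigenvalue $u_i$ if the automorphism is of the first kind, and $u_i^{-1}$ if it is of the second kind. In both cases this eigenvalue generates $K_i$, which proves (2). For (3), an automorphism that fixes $\varepsilon_i$ must be of the first kind, so it is conjugation by an element of the centraliser of $\varepsilon_i$.
\end{proof}

\subsection{The amalgam}

Take copies $A_0,\dots,A_m$ of $\SL_3(\Z)$, and amalgamate each $A_i$ with $V$ by identifying $\varepsilon_i\in A_i$ with $e_i\in V$. Let $S$ be the resulting group. It is the fundamental group of a star of groups with $V$ at the centre, and we write $T$ for its Bass--Serre tree.

Given $\underline v=(v_0,\dots,v_m)\in\prod_iC_V(e_i)$, there is a \emph{twist} $\theta_{\underline v}\in\Aut(S)$ defined by
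\[
\theta_{\underline v}|_V=\mathrm{id},\qquad \theta_{\underline v}(a)=v_i^{-1}av_i\quad\text{for } a\in A_i.
\]
The map $\underline v\mapsto\theta_{\underline v}$ is a homomorphism.

\begin{theorem}\label{t:S}
The group $S$ is finitely generated, perfect and centreless, and it is finitely presented if $W$ is. The twists form a complement to the inner automorphisms, and
\[
\Aut(S)\cong S\rtimes(\Z^{m+1}\times P).
\]
\end{theorem}

\begin{proof}
The finiteness properties are clear. Every generator $x_i$ of $V$ lies in one of the perfect groups $A_k$, so these groups generate $S$, and $S$ is perfect.

The edge stabilisers in $T$ are cyclic and the vertex stabilisers are not. So each vertex stabiliser fixes only its own vertex, and therefore contains its centraliser in $S$. As $V$ and the $A_i$ are centreless, their centralisers in $S$ are trivial. In particular, $S$ is centreless.

If $\theta_{\underline v}$ is conjugation by $g\in S$, then $g$ centralises $V$, so $g=1$. Each $v_i$ then centralises $A_i$, so $\underline v=1$. Thus $\prod_iC_V(e_i)$ injects into $\Out(S)$. By Lemma \ref{l:cent}, it remains to show that every $\phi\in\Aut(S)$ is the product of an inner automorphism and a twist.

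\smallskip
We first show that $\phi$ permutes the vertex stabilisers. Each $\phi(A_k)$ fixes a vertex, by property FA. The elements $x_i$ and $x_ix_j$ all lie in the groups $A_k$, so their images under $\phi$ fix vertices. By \S\ref{ss:trees}, $\phi(V)$ fixes a vertex. Hence $\phi$ maps every vertex stabiliser into a vertex stabiliser, and the same is true of $\phi^{-1}$. Since no vertex stabiliser is contained in another, $\phi$ permutes them.

Call a vertex \emph{central} if its stabiliser is conjugate to $V$, and \emph{peripheral} otherwise. The permutation defined by $\phi$ preserves these two classes, because $V$ maps onto $\Z$ and $\SL_3(\Z)$ does not. It also preserves adjacency. Indeed, by Lemma \ref{l:SL}(1), the stabilisers of two distinct edges at a peripheral vertex intersect trivially. A geodesic of length at least three from a central vertex to a peripheral one contains two such edges. So a central vertex and a peripheral vertex are adjacent if and only if their stabilisers intersect non-trivially.

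\smallskip
After composing with an inner automorphism, we may assume that $\phi(V)=V$. For each $i$ there are then an index $j$ and an element $v_i\in V$ such that $\phi(A_i)=v_iA_jv_i^{-1}$. Intersecting with $V$ gives $\phi(\<e_i\>)=v_i\<e_j\>v_i^{-1}$. The map
\[
\psi_i\colon A_i\to A_j,\qquad \psi_i(a)=v_i^{-1}\phi(a)v_i,
\]
is therefore an isomorphism that takes $\<\varepsilon_i\>$ onto $\<\varepsilon_j\>$. Lemma \ref{l:SL}(2) shows that $j=i$. It follows that $\phi(e_i)$ is conjugate in $V$ to $e_i^{\pm1}$ for every $i$.

By Lemma \ref{l:rigid}, $\phi|_V$ is an inner automorphism of $V$. We may thus assume that $\phi|_V$ is the identity, and choose $v_i$ and $\psi_i$ as above for this new $\phi$. Now $\psi_i(e_i)=v_i^{-1}e_iv_i$ equals $e_i$ or $e_i^{-1}$. Lemma \ref{l:cent} shows that $e_i$ is not conjugate to its inverse in $V$. So $v_i\in C_V(e_i)$ and $\psi_i$ fixes $e_i$. By Lemma \ref{l:SL}(3), $\psi_i$ is conjugation by a power of $e_i$. Hence $\phi$ acts on each $A_i$ as conjugation by an element of $C_V(e_i)$, which means that $\phi$ is a twist.
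\end{proof}

\subsection{Proof of Theorem \ref{tB}}

Suppose that $P$ is recursively presented, and take $S$ to be finitely presented. The factor $\Z^{m+1}$ in $\Out(S)$ can be removed by absorbing it into the group. Let
\[
\Gamma=S\rtimes\Z^{m+1}\le\Aut(S).
\]
This is a finitely presented normal subgroup of $\Aut(S)$, with quotient $P$. Its commutator subgroup is $S$, so Lemma \ref{l:char} gives $\Aut(\Gamma)=\Aut(S)$. Therefore $\Out(\Gamma)\cong P$.

Conversely, let $\Gamma$ be given by a finite presentation with $n$ generators. Consider the pairs of $n$-tuples of words that define mutually inverse automorphisms of $\Gamma$. They form a recursively enumerable set, because only finitely many equations have to be verified in $\Gamma$. Take one generator of $\Out(\Gamma)$ for each pair in an enumeration of this set. A word in these generators is trivial in $\Out(\Gamma)$ if and only if some element of $\Gamma$ conjugates the $n$ generators to their images. This condition is recursively enumerable too, so $\Out(\Gamma)$ is recursively presented. \qed

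\section{Countable ordinals as heights of automorphism towers}\label{s:5}

We can now transfer normaliser towers from countable groups to the automorphism towers of finitely generated groups, with no change in height.

\begin{theorem}\label{t:transfer}
Let $P$ be a countable, locally soluble group and let $H\le P$ be finitely generated. There is a finitely generated centreless group $G$ whose automorphism tower has the same height as the normaliser tower of $H$ in $P$. If $P$ is recursively presented and $H$ is finitely presented, then $G$ can be chosen to be finitely presented.
\end{theorem}

\begin{proof}
Take $S$ as in Theorem \ref{t:S}, and let $G=S\rtimes(\Z^{m+1}\times H)\le\Aut(S)$. This group has the required finiteness properties. The group $\Out(S)=\Z^{m+1}\times P$ is locally soluble, so Corollary \ref{c:tower} shows that $G$ is centreless and that
\[
G_\alpha=S\rtimes\bigl(\Z^{m+1}\times N^\alpha(H)\bigr)
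\]
for every ordinal $\alpha$.
\end{proof}

\subsection{The existence statements in Theorems \ref{tA} and \ref{tC}}

Let $X\subseteq\N$ and let $\alpha\le\omega_1^X$. For Theorem \ref{tA}, take $X=\emptyset$. If $\alpha=0$, we apply Theorem \ref{t:transfer} with $P=H=1$.

If $\alpha>0$, there is an infinite linear order $I$, computable from $X$, whose largest well-ordered initial segment has type $\alpha$. When $\alpha<\omega_1^X$, we can take $\alpha$ followed by a copy of the negative integers. When $\alpha=\omega_1^X$, we use Harrison's theorem \cite{Har}, in its relativised form: there is a linear order, computable from $X$, of type $\omega_1^X\cdot(1+\eta)$, where $\eta$ is the order type of $\Q$.

Let $P=P(I)$ and $H=\<\sigma_0\>\cong\Z/2$. By Lemma \ref{l:locfin}, $P$ is locally soluble. Proposition \ref{p:clock} and Theorem \ref{t:transfer} give a finitely generated centreless group $G$ with $\tau(G)=\alpha$.

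If $X=\emptyset$, then $P$ is recursively presented, so $G$ can be taken to be finitely presented. For general $X$, we take $B_0=D$ in Proposition \ref{p:W}. The relators of $P$, and hence those of $D$, are recursively enumerable in $X$. Each later step in the construction of $G$ adds finitely many generators and relators. So the word problem of $G$ is recursively enumerable in $X$. \qed

\begin{remark}
For $\alpha>0$, the group $G$ has a subgroup $S\rtimes\Z^{m+1}$ of index two whose automorphism tower has height $1$. Thus, among finitely presented centreless groups, passing to a subgroup of index two can reduce the height from $\CK$ to $1$.
\end{remark}

\section{The Church--Kleene bound}\label{s:6}

Thomas's proof that finitely generated groups have countable height uses Fodor's lemma. We replace this with a bounding argument of the kind that is standard in the theory of inductive definitions. Kaplan and Shelah \cite{KS} used Lemma \ref{l:KS} in a related way to bound the heights of countable groups.

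\begin{theorem}\label{t:upper}
Let $G$ be a finitely generated centreless group whose word problem is recursively enumerable in $X$. Then $\tau(G)\le\omega_1^X$.
\end{theorem}

\begin{proof}
Let $\delta=\omega_1^X$ and $\A=L_\delta[X]$. The set $\A$ is admissible, its ordinals are those less than $\delta$, and it contains $\omega$ and every subset of $\omega$ that is arithmetical in $X$. In particular it contains a copy of $G$. Admissibility allows us to use $\Delta_1$-separation, $\Sigma_1$-collection and $\Sigma_1$-recursion in $\A$; see \cite[Chapter I]{Ba}. All definitions over $\A$ may involve parameters from $\A$.

Let $\underline a=(a_1,\dots,a_n)$ generate $G$. For an ordinal $\alpha$ and a tuple $\underline u\in (G_\alpha)^n$, define
\[
R_\alpha(\underline u)=\{(y,y')\in G_\alpha\times G_\alpha\mid w(y,\underline u)=1\Leftrightarrow w(y',\underline a)=1\text{ for every word }w\}.
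\]
Suppose that $\phi\in\Aut(G_\beta)$ for some $\beta\ge\alpha$, and that $\phi(\underline u)=\underline a$. Then Lemma \ref{l:KS}(1) gives
\begin{equation}\label{e:graph}
R_\alpha(\underline u)=\{(y,y')\in G_\alpha\times G_\alpha\mid \phi(y)=y'\}.
\end{equation}

Taking $\beta=\alpha$, we see that $\Aut(G_\alpha)$ consists of those relations $R_\alpha(\underline u)$ that are graphs of automorphisms. If the group $G_\alpha$ belongs to $\A$, then $R_\alpha(\underline u)$ belongs to $\A$ and is a $\Sigma_1$ function of $G_\alpha$ and $\underline u$. Being the graph of an automorphism is a $\Delta_0$ condition. So the full group $\Aut(G_\alpha)$ belongs to $\A$, and it is a $\Sigma_1$ function of $G_\alpha$. We realise $G_{\alpha+1}$ as the union of $G_\alpha$ with the set of pairs $(G_\alpha,\phi)$ where $\phi$ is not inner. By $\Sigma_1$-recursion, $G_\alpha\in\A$ for all $\alpha<\delta$, and the function $\alpha\mapsto G_\alpha$ is $\Sigma_1$ over $\A$.

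\smallskip
We must show that every $\phi\in\Aut(G_\delta)$ is inner. Because $\underline a$ is finite, the tuples $\underline u=\phi^{-1}(\underline a)$ and $\underline v=\phi(\underline a)$ lie in $G_{\alpha_0}$ for some $\alpha_0<\delta$. For $\alpha_0\le\beta<\delta$, equation (\ref{e:graph}) says that $R_\beta(\underline u)$ and $R_\beta(\underline v)$ are the parts of the graphs of $\phi$ and $\phi^{-1}$ that lie in $G_\beta\times G_\beta$.

Let $\alpha_0\le\alpha<\delta$. For each $y\in G_\alpha$ there is $\beta<\delta$ such that $y$ lies in the domains of both $R_\beta(\underline u)$ and $R_\beta(\underline v)$. By $\Sigma_1$-collection, a single $\beta<\delta$ works for all $y\in G_\alpha$. Let $f(\alpha)$ be the least such $\beta\ge\alpha$. For given $\alpha$ and $\beta$ the condition is $\Delta_1$, so the function $f$ is $\Sigma_1$ over $\A$. By definition,
\[
\phi^{\pm1}(G_\alpha)\subseteq G_{f(\alpha)}.
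\]

Define $\alpha_{k+1}=f(\alpha_k)$ for $k\in\N$. Since $\omega\in\A$, the sequence $(\alpha_k)$ belongs to $\A$, and so its supremum $\lambda$ is less than $\delta$. As $G_\lambda=\bigcup_kG_{\alpha_k}$, we have $\phi(G_\lambda)=G_\lambda$. In other words, the element $\phi\in G_{\delta+1}$ normalises $G_\lambda$. Lemma \ref{l:KS}(2) now gives $\phi\in G_{\lambda+1}\le G_\delta$. Hence $G_{\delta+1}=G_\delta$.
\end{proof}

A finitely presented group has recursively enumerable word problem, so Theorem \ref{t:upper} completes the proof of Theorem \ref{tA}. It also completes the proof of the first assertion of Theorem \ref{tC}. The second assertion follows, because $\omega_1^X$ is always countable, every countable ordinal is computable from some $X$, and we may take $X$ to encode any given word problem.

\smallskip

The finitely presented groups constructed here contain torsion, and we have no control over the finite quotients of the groups supplied by Higman's theorem. Our methods therefore leave the following question open.

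\begin{question}
Which ordinals are the heights of the automorphism towers of centreless groups that have finite classifying spaces? Which occur for centreless groups that are finitely presented and residually finite?
\end{question}

\end{document}
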